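\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Algebraic hulls and simplicity of the Lyapunov spectrum]
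{Algebraic hulls and simplicity of the Lyapunov spectrum for non-uniformly hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $C^\infty$ diffeomorphism with an ergodic hyperbolic measure that has local product structure, for example a smooth measure or an SRB measure, and let $A$ be a $C^\infty$ linear cocycle over $f$. The invariant structures of $A$ that are smooth along stable and unstable manifolds define an algebraic group $G$. We prove that the measurable algebraic hull of $A$ is the centralizer in $G$ of the Lyapunov operator. As a consequence, we obtain an analog of the theorems of Guivarc'h--Raugi and Goldsheid--Margulis: the Lyapunov spectrum is simple if $G$ contains the special linear group or is the symplectic group. There is no bunching, domination or genericity assumption, so the results apply to $A=Df$. We show that if $f$ has a multiple Lyapunov exponent, then it preserves a finite family of distributions, a finite family of almost complex structures, or a rigid geometric structure, smooth along stable and unstable manifolds.
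\end{abstract}

\maketitle

\section{Introduction}

Non-stationary normal forms give the leaves of a contracting foliation a finite dimensional geometry. They were developed for uniform contractions by Guysinsky and Katok \cite{GK}, and for non-uniform ones by Kalinin and Sadovskaya \cite{KS17} and by Melnick \cite{M}. Their role in rigidity theory is to turn measurable information, such as Lyapunov exponents, into smooth invariant structures. For a single diffeomorphism this usually stops halfway. Normal forms describe the stable and the unstable manifolds separately, and an invariant object that is smooth along one family, such as the stable bundle, is as a rule rough along the other.

The basic test case is the multiplicity of the exponents. For products of independent random matrices it is governed by the Zariski closure of the group that the matrices generate, by the theorems of Furstenberg \cite{Fu}, Guivarc'h and Raugi \cite{GR}, and Goldsheid and Margulis \cite{GM}. For cocycles over hyperbolic systems, criteria for simplicity were found by Bonatti and Viana \cite{BV} and by Avila and Viana \cite{AV07}, and were carried over to non-uniformly hyperbolic systems in \cite{BPV}. These criteria use holonomies of the whole cocycle, which are normally provided by fiber bunching. Without bunching, Viana \cite{V} showed that a typical cocycle has at least two exponents. For cocycles with only one exponent over partially hyperbolic systems, Kalinin and Sadovskaya \cite{KS13} proved continuity of measurable invariant sub-bundles and conformal structures, assuming fiber bunching. The cocycle of most interest for rigidity is the derivative of a hyperbolic system, and it is never fiber bunched. To our knowledge, no counterpart of the results of \cite{GR,GM} was available for it.

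In this paper we obtain such a counterpart for all smooth cocycles over hyperbolic measures with local product structure. The place of the Zariski closure is taken by the smallest algebraic group $G$ to which the cocycle can be reduced smoothly along both stable and unstable manifolds. Theorem \ref{hull} states that the smallest algebraic group to which it can be reduced measurably is the centralizer in $G$ of the Lyapunov operator. In other words, the Oseledets splitting accounts for all invariant algebraic structures that fail to be smooth. It follows that the Lyapunov operator is regular in the semisimple part of $G$. For the derivative cocycle, Theorem \ref{derivative} shows that a multiple exponent always has a geometric cause.

The main step is Theorem \ref{envelope}, which links the two families of normal forms. If an invariant line bundle is smooth along stable manifolds, then the smallest sub-bundle that contains it and is smooth along unstable manifolds is smooth along stable manifolds as well. The proof interpolates on a grid of stable and unstable leaves, in the manner of Journ\'e \cite{J} and de la Llave \cite{dlL}, after normal forms have been used to rescale the grid to a near product. The polynomial sections that we use are a version of the normal forms for cocycles in \cite{BEFR}, and related coordinates appear in \cite{TZ,EPZ,T}. The other ingredients are Ledrappier's invariance principle \cite{L} and Zimmer's amenable reduction \cite{Z}. The comparison of a measurable hull with a regular one is modelled on the work of Filip \cite{Fi} and of Eskin, Filip and Wright \cite{EFW} on the Kontsevich--Zorich cocycle.

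In general our structures are smooth along almost every leaf. For Anosov diffeomorphisms and reductive $G$ we prove that they are smooth on the whole manifold. We do not classify the diffeomorphisms that preserve them.

\section{Statements of results}

\begin{assumptions}\label{ass}
Throughout the paper,\\
$f$ is a $C^\infty$ diffeomorphism of a closed manifold $M$,\\
$\mu$ is an ergodic $f$-invariant probability measure with local product structure,\\
the Lyapunov exponents of $(f,\mu)$ are non-zero and take both signs,\\
$\V$ is a $C^\infty$ real vector bundle of rank $d$ over $M$,\\
and $A:\V\to\V$ is a $C^\infty$ bundle automorphism covering $f$.
\end{assumptions}

\noindent{\bf Local product structure.}
Consider a compact continuous family of local stable manifolds and a compact continuous family of local unstable manifolds, such that each leaf of the first meets each leaf of the second transversally at a single interior point. The set of intersection points is a {\em rectangle}, and it is identified with the product of the two families. We say that $\mu$ has {\em local product structure} if some non-zero product measure on some rectangle is absolutely continuous with respect to $\mu$. This holds for all hyperbolic SRB measures, and in particular for the absolutely continuous ones, by absolute continuity of the stable lamination \cite{BP}. It also holds for hyperbolic equilibrium states of H\"older potentials, by the codings of \cite{Sa,BO}.

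\begin{definition}
A measurable section of a smooth fiber bundle over $M$ is {\em $s$-smooth} if, for $\mu$-a.e.\ $x$, on some neighborhood of $x$ in $W^s(x)$ it coincides with a $C^\infty$ section almost everywhere with respect to the conditional measure. We define {\em $u$-smooth} sections in the same way using $W^u(x)$. A section is {\em leafwise smooth} if it is both $s$-smooth and $u$-smooth.
\end{definition}

Sub-bundles are regarded as sections of Grassmann bundles. For smooth $\mu$, leafwise smoothness implies smoothness in the sense of Whitney on sets of measure close to one \cite{dlL}. We will not use this fact.

\vskip.2cm
\noindent{\bf Algebraic hulls.}
Let $\mathrm{Fr}(\V)$ be the frame bundle. A {\em reduction} of $A$ to a Zariski closed subgroup $G\subset \GL(d,\R)$ is an $A$-invariant measurable section of $\mathrm{Fr}(\V)/G$. It singles out a $G$-orbit of frames at almost every point. By the descending chain condition there is a leafwise smooth reduction with minimal group $G$. Inside it there is a measurable reduction with minimal group $H\subset G$. We call $G$ the {\em smooth hull} and $H$ the {\em measurable hull} of $A$. The latter is Zimmer's algebraic hull. Both are unique up to conjugacy, see Lemma \ref{constant}.

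Let $\la_1<\dots<\la_r$ be the Lyapunov exponents of $A$ and let $\V=\V^1\oplus\dots\oplus\V^r$ be the Oseledets splitting. The spectrum is {\em simple} if $r=d$. The endomorphism that acts on $\V^i$ as multiplication by $\la_i$ is $A$-invariant. Hence in the frames of the $H$-reduction it is a constant matrix $X$, which we call the {\em Lyapunov operator}.

\begin{theorem}[Measurable and smooth hulls]\label{hull}
Under Assumptions \ref{ass}, the Lyapunov operator $X$ belongs to the Lie algebra $\g$ of $G$, and
$$
H=Z_G(X)=\{\,g\in G:\ gXg^{-1}=X\,\}.
$$
In particular, $Z_G(X)$ is amenable.
\end{theorem}

\begin{corollary}\label{simple}
The image of $X$ in the quotient of $\g$ by its solvable radical lies in an open Weyl chamber. If $G\supset\SL(d,\R)$, or if $\g$ is $\mathfrak{sp}(d,\R)$ or $\R\oplus\mathfrak{sp}(d,\R)$, then the Lyapunov spectrum of $A$ is simple.
\end{corollary}

Here $\mathfrak{sp}(d,\R)$ is the symplectic algebra of $\R^d$. Theorem \ref{hull} rests on the following regularity result.

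\begin{theorem}[Smooth envelopes]\label{envelope}
Let $\ell\subset\V$ be an $A$-invariant $s$-smooth line bundle. Then there is a smallest $u$-smooth sub-bundle $\cS\subset\V$ containing $\ell$. It is $A$-invariant and $s$-smooth.
\end{theorem}

\vskip.1cm
\noindent{\bf The derivative cocycle.}
Now we take $\V=TM$ and $A=Df$, so that a reduction to $G$ is an invariant $G$-structure. Recall that $G$ is of {\em finite type} if some prolongation of $\g$ is zero. This is the condition for $G$-structures to be rigid.

\begin{theorem}[Multiple exponents force a geometric structure]\label{derivative}
Under Assumptions \ref{ass}, at least one of the following holds.
\vskip.1cm
\noindent{\bf (i)} The Lyapunov spectrum of $(f,\mu)$ is simple.
\vskip.1cm
\noindent{\bf (ii)} $Df$ preserves a leafwise smooth finite family of proper non-zero subspaces.
\vskip.1cm
\noindent{\bf (iii)} $Df$ preserves a leafwise smooth finite family of almost complex structures.
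\vskip.1cm
\noindent{\bf (iv)} $Df$ preserves a leafwise smooth $G$-structure, where $G$ is reductive, absolutely irreducible and of finite type.
\vskip.1cm
\noindent If $\dim M=3$, then (i) or (ii) holds. If $\dim M=4$ and $f$ is symplectic, then (i), (ii) or (iii) holds.
\end{theorem}

The products $f\times f$ and the holomorphic diffeomorphisms are the obvious sources of multiple exponents, and they fall under (ii) and (iii).

\begin{theorem}[Anosov diffeomorphisms]\label{anosov}
Let $f$ be a transitive Anosov diffeomorphism and let $\mu$ be the equilibrium state of a H\"older potential. If the smooth hull $G$ of $A$ is reductive, then the reduction to $G$ coincides almost everywhere with an invariant $C^\infty$ reduction over $M$. In particular, if (i) and (ii) in Theorem \ref{derivative} fail, then (iii) or (iv) holds with a structure that is $C^\infty$ on $M$.
\end{theorem}

\section{Conditional measures and polynomial sections}

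We use \cite{BP} as a reference for Pesin theory. Each statement in this section has a counterpart obtained by replacing $f$ with $f^{-1}$, and we use both.

We fix $c>0$ smaller than the absolute values of all exponents of $(f,\mu)$, and $\La>0$ such that $\|Df^{\pm1}\|$ and $\|A^{\pm1}\|$ are at most $e^\La$. We write $a_n\lesssim b_n$ if for every $\e>0$ there is $C_\e$ such that $a_n\le C_\e e^{\e n}b_n$. The constant may depend on the base point $x$ and on the order of the derivatives involved, but not on the other variables.

\subsection{Conditional measures}
By \cite{LS} there is a measurable partition $\xi^u$ whose atom $\xi^u(x)$ is, for a.e.\ $x$, a relatively compact neighborhood of $x$ in $W^u(x)$, and such that the partitions $f^{-n}\xi^u$ increase to the partition into points. We denote its conditional measures by $\mu^u_x$. They are normalized restrictions of locally finite measures on the leaves. The words ``almost everywhere'' on a leaf refer to these measures. The corresponding objects for $f^{-1}$ are $\xi^s$ and $\mu^s_x$.

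We work on an invariant set of full measure, whose points we call {\em typical}, and we shrink it when needed. Given finitely many measurable sections, we may assume by the Besicovitch density theorem that each typical point lies in the supports of both leafwise measures, and is a point of approximate continuity of these sections along both leaves. Then on an open subset of a leaf,
\begin{equation}\label{typical}
\parbox{.85\textwidth}{\em a closed set of full measure contains all typical points, and a continuous version of one of the given sections agrees with it at all typical points.}
\end{equation}

\subsection{Polynomial sections}
Let $\W$ be $\V$, its dual $\V^*$, or the trivial line bundle, with the induced automorphism, again denoted by $A$. Sections are pushed forward by $(f_*q)(fz)=A\,q(z)$. To compare vectors at different points we embed $\W$ in a trivial bundle. Derivatives along leaves are measured in the induced Riemannian metric.

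By \cite[Theorem 2.5 and Lemma 4.1]{KS17}, the stable manifolds have tempered charts in which all iterates of $f$ are polynomials of bounded degree that contract a ball of tempered radius exponentially. Hence for a typical $x$, a compact set $D\subset W^s(x)$, $k\ge1$ and $\e>0$,
\begin{equation}\label{contract}
\parbox{.85\textwidth}{\em the derivatives of orders $1,\dots,k$ of $f^m:f^jD\to M$ along the leaf are at most $Ce^{\e j-cm}$ for all $j,m\ge0$.}
\end{equation}
For $w\in\R$ we denote by $\cP^s_x(w)$ the space of $C^\infty$ sections $q$ of $\W$ over $W^s(x)$ such that
$$
\|f^j_*q\|_{C^k(f^jD)}\lesssim e^{wj}\quad\text{for all $k$ and all compact }D\subset W^s(x).
$$
We call such sections {\em polynomial}. The space $\cP^s_x(w)$ depends only on the leaf, and $f_*$ maps it onto $\cP^s_{fx}(w)$. When a polynomial section is multiplied by a polynomial function, the numbers $w$ add.

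The $N$-jets of sections of $\W$ over $M$ form a continuous linear cocycle, to which the Oseledets theorem applies. The $N$-jets along $W^s(x)$ form its quotient by an invariant measurable sub-bundle, and we give them the quotient norm.

\begin{lemma}\label{poly}
Let $x$ be typical and $cN>|w|+\La$. Taking the $N$-jet at $x$ is an isomorphism from $\cP^s_x(w)$ onto the space of $N$-jets along $W^s(x)$ with forward exponent at most $w$.
\end{lemma}

\begin{proof}
The jet of $q\in\cP^s_x(w)$ has exponent at most $w$, as one sees at the return times to a set where the two norms on jets are comparable. If this jet is zero, then integrating along curves of length $O(e^{-cj})$ gives $|f^j_*q|\lesssim e^{(w-c(N+1))j}$ on $f^jD$. Applying $f^{-j}_*$ and letting $j\to\infty$ we get $q=0$.

A jet along $W^s(x)$ with exponent at most $w$ lifts to a jet on $M$ with exponent at most $w$. We represent the image of the lift under $f^j_*$ by a smooth section $q_j$ over $M$ with $\|q_j\|_{C^k}\lesssim e^{wj}$ for every $k$. Then
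\begin{equation}\label{remainder}
r_j=f_*q_{j-1}-q_j\ \text{ has zero $N$-jet at $f^jx$, \ and }\ \|r_j\|_{C^k}\lesssim e^{wj}.
\end{equation}
We set $q=q_0-\sum_{j\ge1}f^{-j}_*r_j$ on $W^s(x)$, so that $f^i_*q=q_i-\sum_{j>i}f^{i-j}_*r_j$. By \eqref{contract} and the Leibniz rule, for every $\e>0$
$$
\|f^{i-j}_*r_j\|_{C^k(f^iD)}\le C e^{(w+\e)j}\,e^{(\La-c(N+1))(j-i)}.
$$
Thus the series converges in each $C^k$, and $q$ is an element of $\cP^s_x(w)$ with the required jet.
\end{proof}

So $\cP^s(w)$ is a finite dimensional measurable bundle with an Oseledets splitting. We give it the norm of the $N$-jet, which dominates the value at $x$. A polynomial section is {\em homogeneous of exponent} $w$ if its jets of all orders lie in the Oseledets spaces with exponent $w$. By Lemma \ref{poly}, for $q\in\cP^s_x(w)$ it suffices to check one order $N$ as above. Products of homogeneous elements are homogeneous, since upper bounds on the forward and backward growth of jets multiply.

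The next lemma fits the stable and unstable polynomials together and controls the result off the two leaves.

\begin{lemma}\label{adapted}
Let $x$ be typical and let $\zeta\in\W_x$ lie in the Oseledets space with exponent $w$. There is a smooth section $q$ over $M$ with $q(x)=\zeta$ and the following properties.
\begin{itemize}
\item[(1)] Near $x$, the restrictions of $q$ to $W^s(x)$ and to $W^u(x)$ coincide with homogeneous polynomial sections of exponent $w$.
\item[(2)] Suppose that points $y$ and $z$, depending on $n$, satisfy
$$
\dist(f^jy,f^jx)\lesssim e^{-c(n-j)},\quad \dist(f^jy,f^jz)\lesssim e^{-cn}\quad\text{for }0\le j\le n.
$$
Then $q^{(n)}=e^{-wn}f^n_*q$ satisfies
$$
|q^{(n)}(f^ny)|\lesssim1\quad\text{and}\quad |q^{(n)}(f^ny)-q^{(n)}(f^nz)|\lesssim e^{-cn}.
$$
The same holds with $f^{-1}$ and $-w$ in place of $f$ and $w$.
\end{itemize}
Similarly, for $\zeta\in T^*_xM$ in the Oseledets space with exponent $w$, there is a function $q$ with $q(x)=0$ and $d_xq=\zeta$ satisfying (1) and (2). Near $x$ it vanishes on $W^s(x)$ if $w<0$, and on $W^u(x)$ if $w>0$.
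\end{lemma}

We call such sections and functions {\em adapted}.

\begin{proof}
We take $cN>|w|+\La$ and lift $\zeta$ to an $N$-jet on $M$ in the Oseledets space with exponent $w$. Lemma \ref{poly} extends its restrictions to $W^s(x)$ and $W^u(x)$ to homogeneous polynomial sections. In a chart where the two leaves are coordinate planes, we correct a representative of the jet by terms with zero $N$-jet so that (1) holds.

For (2) we use \eqref{remainder} with $q_0=q$ and write $f^n_*q=q_n+\sum_{j=1}^nf^{n-j}_*r_j$. The term $q_n$ satisfies the required bounds. For the other terms we have
$$
|r_j(f^jy)|\lesssim e^{wj-cN(n-j)},\qquad |r_j(f^jy)-r_j(f^jz)|\lesssim e^{wj-cN(n-j)}e^{-cn}.
$$
The maps $A^{n-j}$ at $f^jy$ and $f^jz$ have norm at most $e^{\La(n-j)}$, and their difference is $\lesssim e^{\La(n-j)}e^{-cn}$. Summing over $j$ gives (2). The argument for $f^{-1}$ is the same.

For functions we use the jets that vanish at the base point. Since $f_*$ does not change the values of a function, $\cP^s_x(w)=0$ for $w<0$. This and its counterpart give the last statement.
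\end{proof}

Now let $\E\subset\W$ be an invariant measurable sub-bundle, and let $\cP=\cP^s(w)$ consist of sections of $\W^*$. We denote by $\cN_x\subset\cP_x$ the subspace of sections that annihilate $\E$ almost everywhere on $\xi^s(x)$.

\begin{lemma}\label{norming}
The sub-bundle $\cN$ is invariant. There is a measurable function $\eta>0$ such that for every $Y\subset\xi^s(x)$ with $\mu^s_x(Y)>1-\eta(x)$ and every $q\in\cP_x$,
$$
\esssup_{y\in Y}\,\big\|\,q(y)|_{\E_y}\big\|\ \ge\ \eta(x)\,\dist(q,\cN_x).
$$
\end{lemma}

\begin{proof}
As $f\xi^s(x)\subset\xi^s(fx)$, we have $\cN_{fx}\subset f_*\cN_x$. Thus $\dim\cN_x$ is monotone along orbits, hence constant, and $\cN$ is invariant. The $L^2$ and $L^\infty$ norms of $q|_\E$ on $\xi^s(x)$ are norms on the finite dimensional space $\cP_x/\cN_x$, and so both are equivalent to $\dist(q,\cN_x)$. Therefore a set of sufficiently small measure carries at most half of the $L^2$ norm.
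\end{proof}

Finally, let $q_i\in\cP_x$ be homogeneous of exponents $w_i$ and linearly independent modulo $\cN_x$. The Oseledets theorem, applied to $\cP/\cN$, shows that for all real vectors $a=(a_i)$
\begin{equation}\label{lower}
|a|\ \lesssim\ \dist\Big(\sum_i a_i\,e^{\mp w_in}f^{\pm n}_*q_i,\ \cN_{f^{\pm n}x}\Big).
\end{equation}

\section{Proof of Theorem \ref{envelope}}

On each unstable leaf near a typical point, the bundle $\cS$ can be recovered approximately from the values of $\ell$ at the intersections with finitely many stable leaves. These values vary smoothly with the unstable leaf. We iterate this recovery until the error is smaller than any loss caused by the cocycle.

\subsection{Construction of $\cS$}
Consider the germs at $x$ of smooth sections of $\V^*$ along $W^u(x)$ that annihilate $\ell$ almost everywhere. We define $\cS_x\subset\V_x$ as the common kernel of their values at $x$. Here and below, sets defined by the existence of a smooth germ with given properties are analytic, and hence measurable. The family $\cS$ is invariant, so it has constant dimension $k$. It contains $\ell$ by \eqref{typical}.

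We choose $d-k$ such germs that are independent at $x$. At a typical point $y\in W^u(x)$ near $x$ their common kernel contains $\cS_y$ and has dimension $k$. Hence $\cS$ is $u$-smooth. By the definition, it lies in every $u$-smooth sub-bundle containing $\ell$. It remains to prove that $\cS$ is $s$-smooth.

The conditional measures may be carried by proper submanifolds of the leaves, and we take this into account as follows. Let $T^u_x\subset T_xW^u(x)$ be the common kernel of the differentials of the germs of smooth functions on $W^u(x)$ that vanish almost everywhere. This is an invariant sub-bundle. A maximal set of such functions with independent differentials defines a submanifold $Z^u(x)\subset W^u(x)$ of full measure near $x$, and as above it is tangent to $T^u$ at typical points. We define $T^s$ and $Z^s(x)$ in the same way. If $\mu$ is smooth, then $Z^u(x)$ and $Z^s(x)$ are simply neighborhoods of $x$ in the leaves.

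For a typical $x$, Lemma \ref{adapted} provides
\begin{itemize}
\item adapted functions $u=(u_i)$, of exponents $-\chi_i<-c$, whose differentials restrict to a basis of $(T^u_x)^*$;
\item adapted functions $s=(s_i)$, of exponents $\chi_i'>c$, whose differentials restrict to a basis of $(T^s_x)^*$;
\item adapted sections $e_1,\dots,e_k$ of $\V^*$, of exponents $w_1,\dots,w_k$, whose values at $x$ restrict to a basis of $\cS_x^*$.
\end{itemize}
We also take an adapted section $e_0$ of $\V^*$ with $e_0(x)$ in the annihilator $\cS_x^\perp$. Since $\cS^\perp$ is invariant, the possible values $e_0(x)$ span $\cS_x^\perp$.

\begin{lemma}\label{independent}
No non-zero polynomial in $s$ vanishes almost everywhere near $x$ in $W^s(x)$, and similarly for $u$ and $W^u(x)$. If $P_1,\dots,P_k$ are polynomials and $\sum P_a(u)e_a$ annihilates $\ell$ almost everywhere near $x$ in $W^u(x)$, then all $P_a$ are zero.
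\end{lemma}

\begin{proof}
If $P(s)$ vanishes almost everywhere near $x$, then its differential vanishes on $T^s_y$ at the nearby typical points $y$. Hence all partial derivatives of $P$ also vanish almost everywhere, and $P=0$ by induction on the degree. In the second statement, the section annihilates $\cS_y$ at the nearby typical points, by the definition of $\cS_y$. The $e_a$ are independent on $\cS_y$, so each $P_a(u)$ vanishes almost everywhere.
\end{proof}

\subsection{The grid}
We fix integers
$$
m\ge 2\La/c+1\quad\text{and}\quad N>10\,m\La/c,
$$
and set $w_*=(N+1)\La$. We apply Lemma \ref{norming} with $w=w_*$ in three cases:
\begin{itemize}
\item[(a)] sections of $\V^*$ along $W^u$, with $\E=\ell$;
\item[(b)] functions along $W^s$, with $\E$ the trivial line bundle;
\item[(c)] sections of $\V^*$ along $W^s$, with $\E=\cS$.
\end{itemize}
We choose a number $\eta>0$ and a set $\Omega_0$ with $\mu(\Omega_0)>0.9$ on which the three functions given by the lemma exceed $\eta$. We may assume that for $x'\in\Omega_0$ and $j\ge0$ the sets $f^{-j}\xi^u(x')$ and $f^j\xi^s(x')$ have leafwise diameter at most $Ce^{-cj}$.

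Let $R$ be a positive measure subset of a rectangle on which $\mu$ is equivalent to the product measure from the definition of local product structure. Next we choose a compact set $K$ of typical points with the following properties. The local stable and unstable manifolds of its points have uniform size, vary continuously, and satisfy \eqref{contract} and its counterpart uniformly for $j=0$ and orders up to $N$. The bundles $T^u$, $T^s$ and $\cS$ are continuous on $K$. At the points of $K$ the submanifolds $Z^u$ and $Z^s$, viewed as graphs, and the smooth versions of $\cS$ along $W^u$ and of $\ell$ along $W^s$ are defined on balls of a fixed radius and have uniformly bounded $C^N$ norms. We take $\mu(K)$ so close to $1$ that $\mu(K\cap R)>0$ and the set
$$
\Omega=\{\,x'\in\Omega_0:\ \mu^u_{x'}(K)>1-\eta/2\ \text{ and }\ \mu^s_{x'}(K)>1-\eta/2\,\}
$$
has measure greater than $0.8$.

We fix a typical $x\in K\cap R$. By the ergodic theorem there are infinitely many $n$ for which both $f^nx$ and $f^{-n}x$ lie in $\Omega$. From now on $n$ is large and of this kind. We set
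$$
Y_n=f^{-n}\big(\xi^u(f^nx)\cap K\big)\cap K\cap R,\qquad
T_n=f^{n}\big(\xi^s(f^{-n}x)\cap K\big)\cap K\cap R.
$$
By the martingale convergence theorem, the relative measures of $K\cap R$ in $f^{-n}\xi^u(f^nx)$ and in $f^n\xi^s(f^{-n}x)$ tend to $1$. Hence
\begin{equation}\label{large}
\mu^u_{f^nx}(f^nY_n)>1-\eta\quad\text{and}\quad\mu^s_{f^{-n}x}(f^{-n}T_n)>1-\eta.
\end{equation}
For $y\in Y_n$ and $t\in T_n$ the point $[y,t]=W^s_{loc}(y)\cap W^u_{loc}(t)$ is at distance $O(e^{-cn})$ from $y$ and from $t$. On $R$, the conditional measures are absolutely continuous with respect to the factors of the product measure, and the product measure gives no mass to $\mu$-null sets. Therefore $[y,t]$ is typical for almost every pair $(y,t)$, and then it lies in $Z^s(y)\cap Z^u(t)$ by \eqref{typical}. This is the only use of the local product structure in the proof.

\subsection{Rescaling}
We set
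$$
\hat u_i=e^{\chi_in}u_i,\qquad \hat s_i=e^{\chi_i'n}s_i,\qquad \hat e_a=e^{-w_an}e_a\ \ (1\le a\le k),\qquad \delta=e^{-cn/(2m)}.
$$
By Lemma \ref{adapted}(2), we have $|\hat u(y)|\lesssim1$, $|\hat s(t)|\lesssim1$, and
\begin{equation}\label{product}
|\hat u([y,t])-\hat u(y)|\lesssim e^{-cn},\qquad |\hat s([y,t])-\hat s(t)|\lesssim e^{-cn}.
\end{equation}
We use $\hat u$ as a coordinate on $Z^u(t)$ and $\hat s$ as a coordinate on $Z^s(y)$, and denote by $\partial^i$ the derivatives of order $i$ in these coordinates. Note that $\hat u(t)=0$ and $\hat s(y)=0$. We restrict both manifolds to coordinate balls of a common radius, at least $1$ and $\lesssim 1$, that contain the typical points $[y,t]$. In $M$ these balls have diameter $\lesssim e^{-cn}$.

On $Z^u(t)$ we define an $\R^k$-valued function $B^t$ by requiring that
$$
e_0=\sum_a B^t_a\,\hat e_a\quad\text{on the smooth version of }\cS.
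$$
For $y\in Y_n$ we take a smooth unit section $\tilde v$ that spans the smooth version of $\ell$ along the stable leaf near $f^ny\in K$. On $Z^s(y)$ we set
$$
v=f^{-n}_*\tilde v,\qquad \beta^y=e_0(v),\qquad \tau^y=(\hat e_1(v),\dots,\hat e_k(v)).
$$
Since $\ell\subset\cS$, it follows from \eqref{typical} that
\begin{equation}\label{relation}
\beta^y=B^t\cdot\tau^y\quad\text{at each typical point }[y,t].
\end{equation}

In the original coordinates $\|v\|_{C^N}\lesssim e^{\La n}$, and each derivative in the rescaled coordinates contributes a factor of at most $e^{-cn}$. Thus the functions $B^t$ and $\hat s$ on $Z^u(t)$, and $\beta^y$, $\tau^y$ and $\hat u$ on $Z^s(y)$, all satisfy
\begin{equation}\label{crude}
|\partial^i(\cdot)|\lesssim e^{(2\La-ci)n},\qquad 0\le i\le N.
\end{equation}
Lemma \ref{adapted}(2) shows that $|\tau^y|\lesssim 1$, and that the oscillations of $\hat s$ on $Z^u(t)$ and of $\hat u$ and $\tau^y$ on $Z^s(y)$ are $\lesssim e^{-cn}$. We claim that these three functions satisfy
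\begin{equation}\label{flat}
|\partial^i(\cdot)|\lesssim\delta^i,\qquad 1\le i\le N.
\end{equation}
Indeed, \eqref{crude} gives the bound $e^{-cn}$ for $i\ge m$, and interpolation with the oscillation gives it for $1\le i<m$. This suffices for $i\le 2m$. For $i\ge2m$, \eqref{crude} gives the bound $e^{-cin/2}\le\delta^i$.

\begin{lemma}\label{nodes}
Let $|\cdot|$ denote the norm of the coefficients of a polynomial.
\begin{itemize}
\item[(1)] For real polynomials $Q$ of degree at most $N$, we have $|Q|\lesssim\esssup_{t\in T_n}|Q(\hat s(t))|$.
\item[(2)] There is a set $Y_n'\subset Y_n$, of cardinality independent of $n$, such that $[y,t]$ is typical for all $y\in Y'_n$ and almost all $t\in T_n$, and
$$
|P|\lesssim\max_{y\in Y_n'}|P(\hat u(y))\cdot\tau^y(y)|
$$
for $\R^k$-valued polynomials $P$ of degree at most $N$.
\end{itemize}
\end{lemma}

\begin{proof}
The number $P(\hat u(y))\cdot\tau^y(y)$ is the value of the polynomial section $f^n_*\big(\sum P_a(\hat u)\hat e_a\big)$ on a unit vector of $\ell$ at $f^ny$. The sections $u^\alpha e_a$ are homogeneous, and by Lemma \ref{independent} they are independent modulo $\cN_x$ in case (a). So \eqref{lower}, \eqref{large} and Lemma \ref{norming} give the inequality in (2) with the essential supremum over $Y_n$ on the right.

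We discard the null set of $y$ for which $[y,t]$ is not typical for almost all $t$. Among the linear functionals $P\mapsto P(\hat u(y))\cdot\tau^y(y)$ given by the remaining $y$, we choose a basis whose determinant is at least half of the supremum in absolute value. By Cramer's rule, each of the other functionals is a combination of these with coefficients at most $2$. This proves (2). Part (1) follows from \eqref{lower}, \eqref{large} and Lemmas \ref{independent} and \ref{norming} in case (b).
\end{proof}

We remove a null set from $T_n$ so that \eqref{relation} holds for all $y\in Y_n'$ and $t\in T_n$.

\subsection{Polynomial approximation}

\begin{lemma}\label{approx}
For each $j=0,\dots,N$ there is an $\R^k$-valued polynomial $p_j(\hat u,\hat s)$, of degree less than $j$ in $\hat u$ and in $\hat s$, such that for all $t\in T_n$ and $y\in Y_n'$ the functions
$$
F^t=B^t-p_j\ \text{ on }Z^u(t)\qquad\text{and}\qquad \rho^y=\beta^y-p_j\cdot\tau^y\ \text{ on }Z^s(y)
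$$
satisfy $\ |\partial^iF^t|+|\partial^i\rho^y|\lesssim e^{2\La n}\,\delta^{\max(i,j)}\ $ for $\,0\le i\le N$.
\end{lemma}

\begin{proof}
For $j=0$ we take $p_0=0$ and use \eqref{crude}. Suppose that $p_j$ is given, where $j<N$, and set $E=e^{2\La n}\delta^j$. Let $\bar F^t(\hat u)$ and $\bar\rho^y(\hat s)$ be the Taylor polynomials of degree $j$ of $F^t$ and $\rho^y$. Their coefficients are $\lesssim E$ and the remainders are $\lesssim E\delta$. By \eqref{relation} we have $\rho^y=F^t\cdot\tau^y$ at $[y,t]$. Together with \eqref{product} and the bound on the oscillation of $\tau^y$, this gives
$$
|\bar F^t(\hat u(y))\cdot\tau^y(y)-\bar\rho^y(\hat s(t))|\lesssim E\delta.
$$
By Lemma \ref{nodes}(2), the map $P\mapsto\big(P(\hat u(y))\cdot\tau^y(y)\big)_{y\in Y_n'}$ on polynomials of degree at most $j$ has a linear left inverse $L$ with $\|L\|\lesssim1$. We define
$$
q(\,\cdot\,,\hat s)=L\big((\bar\rho^y(\hat s))_{y\in Y'_n}\big)\qquad\text{and}\qquad p_{j+1}=p_j+q.
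$$
The polynomial $q$ has degree at most $j$ in $\hat u$ and in $\hat s$, and $|q|\lesssim E$. Moreover, $|\bar F^t-q(\,\cdot\,,\hat s(t))|\lesssim E\delta$ for every $t\in T_n$. Since $\hat s$ has oscillation $\lesssim\delta$ on $Z^u(t)$, we obtain
\begin{equation}\label{gain}
|F^t-q|\lesssim E\delta\quad\text{on }Z^u(t).
\end{equation}

Let $i>j$. When $q$ is differentiated $i$ times along $Z^u(t)$, at most $j$ derivatives can fall on the variable $\hat u$, and the others fall on $\hat s$. By \eqref{flat} the result is $\lesssim E\delta^{i-j}=e^{2\La n}\delta^i$. The same holds for $q\cdot\tau^y$ along $Z^s(y)$. So the new functions $F^t-q$ and $\rho^y-q\cdot\tau^y$ satisfy the required bounds for $i\ge j+1$.

In particular, $\rho^y-q\cdot\tau^y$ differs by $\lesssim E\delta$ from a polynomial $Q^y(\hat s)$ of degree at most $j$ with $|Q^y|\lesssim E$. At $[y,t]$ it equals $(F^t-q)\cdot\tau^y$, which is $\lesssim E\delta$ by \eqref{gain}. Using \eqref{product} we get $|Q^y(\hat s(t))|\lesssim E\delta$ for all $t\in T_n$, and so $|Q^y|\lesssim E\delta$ by Lemma \ref{nodes}(1). Thus both new functions satisfy the required bound for $i=0$. The bounds for $0<i\le j$ follow by interpolation between the orders $0$ and $j+1$.
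\end{proof}

\subsection{Smoothness of $\cS$ along stable manifolds}
On $W^s(x)$ we consider the polynomial section
$$
\sigma_n=e_0-\sum_a p_{N,a}(0,\hat s)\,\hat e_a\ \in\ \cP^s_x(w_*).
$$
For $t\in T_n$, its restriction to $\cS_t$ is $\sum F^t_a(t)\,\hat e_a$, where $F^t$ is given by Lemma \ref{approx} with $j=N$. This has norm $\lesssim e^{3\La n}\delta^N$. Hence the restriction of $f^{-n}_*\sigma_n$ to $\cS$ is $\lesssim e^{4\La n}\delta^N$ on $f^{-n}T_n$. By \eqref{large} and Lemma \ref{norming} in case (c), the same bound holds for the distance from $f^{-n}_*\sigma_n$ to $\cN_{f^{-n}x}$. We push a nearest element forward by $f^n$ and compare only the values at $x$. This gives $\sigma_n'\in\cN_x$ with
$$
|\sigma_n'(x)-\sigma_n(x)|\lesssim e^{5\La n}\delta^N.
$$
The right side tends to zero exponentially by the choice of $N$.

Now $\V_x^*$ is the direct sum of $\cS_x^\perp$ and the span of $e_1(x),\dots,e_k(x)$. The projection of $\sigma_n(x)$ to the first summand is $e_0(x)$, and $\sigma_n'(x)\in\cS_x^\perp$ by \eqref{typical}. Hence $\sigma'_n(x)\to e_0(x)$. The image of the evaluation map $\cN_x\to\cS_x^\perp$ is a subspace, so it contains $e_0(x)$, and therefore this map is onto.

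We have shown this for a set of $x$ of positive measure, and so by invariance it holds almost everywhere. We choose sections in $\cN_x$ whose values at $x$ form a basis of $\cS_x^\perp$. Near $x$ their common kernel is a smooth bundle of rank $k$ over $W^s(x)$ that contains $\cS$ almost everywhere. Thus $\cS$ is $s$-smooth, and Theorem \ref{envelope} is proved. \qed

\section{Proof of Theorem \ref{hull} and its consequences}

\subsection{Sub-bundles of the extreme Oseledets spaces}
We use the following theorem of Ledrappier \cite{L}, see also \cite{AV10}. Let $\B$ be a $\sigma$-algebra such that $f^{-1}\B\subset\B$ and the $f^n\B$ generate all measurable sets. Let $\bar A$ be a $\B$-measurable matrix cocycle with $\log\|\bar A^{\pm1}\|\in L^1(\mu)$ and with only one Lyapunov exponent. Then every invariant probability measure of the projectivized cocycle that projects to $\mu$ has $\B$-measurable conditional measures on the fibers. Passing to exterior powers, we see that every measurable invariant sub-bundle is $\B$-measurable.

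\begin{proposition}\label{invariance}
Let $\E$ be a measurable invariant sub-bundle of the Oseledets space $\V^1$ with the smallest exponent. Then $\E$ is $s$-smooth, and $\E\oplus\V^2\oplus\dots\oplus\V^r$ is $u$-smooth.
\end{proposition}

\begin{proof}
Let $\cP=\cP^s(\la_1)$ consist of sections of $\V$. The non-zero jets along $W^s(x)$ with zero value at $x$ have exponents greater than $\la_1$. So, by Lemma \ref{poly}, evaluation at $x$ is an isomorphism $\cP_x\to\V^1_x$.

Let $\B$ be the $\sigma$-algebra of $\xi^s$. The space $\cP_x$ and the norm $\sup_{\xi^s(x)}|q|$ on it depend only on the atom $\xi^s(x)$. We choose $\B$-measurable bases in which this norm is uniformly equivalent to the Euclidean one. Then $f_*$ becomes a $\B$-measurable matrix cocycle $\bar A$. Since $f\xi^s(x)\subset\xi^s(fx)$, the norm $\|\bar A^{-1}\|$ is bounded. Hence $\log|\det\bar A|$ is bounded below. It differs from a bounded function by a measurable coboundary, so it is integrable by the ergodic theorem and recurrence. As $\|\bar A\|\le C|\det\bar A|$, the function $\log\|\bar A\|$ is integrable too. The cocycle $\bar A$ is measurably conjugate to $A|_{\V^1}$, and so it has one exponent.

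By Ledrappier's theorem, the subspace of $\cP_x$ corresponding to $\E_x$ is constant almost everywhere on each atom. Its elements are smooth sections that span $\E$ almost everywhere on the atom. Thus $\E$ is $s$-smooth.

The annihilator of $\E\oplus\V^2\oplus\dots\oplus\V^r$ lies in the Oseledets space of $\V^*$ that has the smallest exponent over $f^{-1}$. So the second statement follows from the first.
\end{proof}

\subsection{Proof of Theorem \ref{hull}}
A rational representation $W$ of $\GL(d,\R)$ defines a smooth bundle over $M$ with an automorphism induced by $A$, and Theorem \ref{envelope} and Proposition \ref{invariance} apply to it. By Chevalley's theorem, every Zariski closed subgroup is the stabilizer of a line in such a representation.

\begin{lemma}\label{constant}
Let $Q$ be a rational representation of $\GL(d,\R)$ or one of its Grassmannians, and let $\sigma$ be an invariant measurable section of the associated bundle with fiber $Q$. In the frames of the $H$-reduction, $\sigma$ is a constant fixed by $H$. If $\sigma$ is leafwise smooth, the same holds for $G$.
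\end{lemma}

\begin{proof}
We give the argument for $G$. The one for $H$ is contained in it. In the frames of the reduction, $\sigma$ defines an $f$-invariant map to $Q/G$. The orbits of $G$ are locally closed \cite[Section 3.1]{Z}, so by ergodicity $\sigma$ takes values almost everywhere in a single orbit $O\cong G/G'$. The frames in which $\sigma$ equals the base point of $O$ form a reduction to $G'$.

This reduction is leafwise smooth. Indeed, along a leaf near a typical point $x$, we choose a smooth frame that lies in the $G$-reduction almost everywhere. In this frame the smooth version of $\sigma$ is a smooth map to $Q$ with values in $O$ at $x$ and almost everywhere. Composing it with a local smooth retraction onto the submanifold $O$, we get a smooth version with values in $G/G'$. By minimality $G'=G$.
\end{proof}

Together with Chevalley's theorem, the lemma shows that the hulls are unique up to conjugacy. It also shows that $X$ is well defined and that $H\subset Z_G(X)$.

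For a rational representation $W$, the Oseledets spaces of the associated bundle are, in the frames of the $H$-reduction, the eigenspaces $W_\la$ of $X$. This is clear for sums of tensor powers of $\R^d$ and its dual, and every $W$ embeds in such a sum.

We write $H$ as the stabilizer of a line $D\subset W$. The corresponding invariant line bundle has one exponent, so $D\subset W_\la$ for some $\la$. Thus $X$ preserves $D$. Hence it lies in the Lie algebra of $H$, and so in $\g$.

Let $U$ be the sum of $D$ and all $W_{\la'}$ with $\la'<\la$, and let $p=\dim U$. The line $D'=\bigwedge^pU$ lies in the eigenspace $W'_{\min}$ of $X$ in $W'=\bigwedge^pW$ with the smallest eigenvalue. We denote the sum of the other eigenspaces by $W'_+$. Let $\ell$ be the invariant line bundle given by $D'$. By Proposition \ref{invariance}, $\ell$ is $s$-smooth and the bundle given by $D'\oplus W'_+$ is $u$-smooth. By Theorem \ref{envelope}, the smallest $u$-smooth bundle $\cS\supset\ell$ is leafwise smooth. By Lemma \ref{constant}, it is given by a $G$-invariant subspace $S\subset W'$. We have
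$$
D'\subset S\subset D'\oplus W'_+,\qquad\text{and hence}\qquad S\cap W'_{\min}=D'.
$$
An element $g\in Z_G(X)$ preserves $S$ and all eigenspaces of $X$. So it preserves $D'$, hence $U$, and hence $D=U\cap W_\la$. Therefore $g\in H$, and $H=Z_G(X)$.

Finally, the measurable hull of a cocycle over an ergodic $\mathbb Z$-action is amenable \cite[Section 9.2]{Z}. \qed

\subsection{Proof of Corollary \ref{simple}}
The operator $\operatorname{ad}X$ is diagonalizable over $\R$. So the centralizer of $X$ in $\g$ maps onto the centralizer of its image in the semisimple quotient, and this image lies in a closed Weyl chamber. If a restricted root vanished on it, then the centralizer would contain a copy of $\mathfrak{sl}(2,\R)$, which contradicts amenability. For $\mathfrak{sl}(d,\R)$ and $\mathfrak{sp}(d,\R)$, the elements of the open Weyl chambers have $d$ distinct eigenvalues, and adding a scalar does not change this. \qed

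\subsection{Proof of Theorem \ref{derivative}}
Let $G$ be the smooth hull of $Df$. It has finitely many connected components. If $\g$ preserves a proper non-zero subspace, then the $G$-orbit of this subspace is finite, and (ii) holds. So we assume that $\g$ is irreducible, and then $G$ is reductive. If $\g$ is not absolutely irreducible, then its commutant contains a complex structure. The $G$-orbit of this structure is finite, and (iii) holds.

Suppose that $\g$ is absolutely irreducible. If it is of finite type, then (iv) holds. By Cartan's theorem \cite{GQS}, the irreducible complex linear Lie algebras of infinite type are $\mathfrak{sl}(d,\mathbb C)$, $\mathfrak{sp}(d,\mathbb C)$, and their sums with the scalars. In the symplectic cases the form is unique up to a scalar, and so it can be taken real. Thus if $\g$ is of infinite type, it is $\mathfrak{sl}(d,\R)$ or $\mathfrak{sp}(d,\R)$, possibly with the scalars added. Then (i) holds by Corollary \ref{simple}.

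If $d=3$ and $\g$ is irreducible, then modulo scalars it is $\mathfrak{sl}(3,\R)$, $\mathfrak{so}(2,1)$ or $\mathfrak{so}(3)$. In the first two cases Corollary \ref{simple} gives three distinct exponents. In the last case $X$ would be scalar, while the exponents take both signs. If $f$ is symplectic and $d=4$, then $\g\subset\mathfrak{sp}(4,\R)$ by Lemma \ref{constant}. If $\g$ is absolutely irreducible, then it is $\mathfrak{sp}(4,\R)$ or $\mathfrak{sl}(2,\R)$ acting on binary cubic forms. In the latter case the exponents are $\pm a$ and $\pm3a$ with $a\ne0$. So the spectrum is simple in both cases. \qed

\subsection{Proof of Theorem \ref{anosov}}
Since $G$ is reductive, the quotient of $\GL_d$ by $G$ is affine. Hence $G$ is the stabilizer of a vector with closed orbit in a rational representation. The reduction is then an invariant leafwise smooth section $\sigma$ of the associated vector bundle, and it suffices to show that $\sigma$ has a $C^\infty$ version on $M$. The conditional measures have full support, so the smooth versions along leaves are unique. By invariance and recurrence they are defined on entire typical leaves.

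We fix a small radius and denote by $D_x$ the ball of this radius around $x$ in $W^u(x)$. For an integer $N$ we let $b(x)$ be the supremum over $D_x$ of the $N$-th derivative of $\sigma$ along the leaf. If $N$ is large enough, we can choose $n$ so that $f^{-n}D_x\subset D_{f^{-n}x}$ and $\|A^n\|\cdot\|Df^{-n}|_{E^u}\|^N\le1/4$, where $A$ now denotes the induced automorphism. Differentiating $\sigma=f^n_*\sigma$ gives
\begin{equation}\label{recursion}
b(x)\le\tfrac14\,b(f^{-n}x)+C\,\|\sigma\|_{C^{N-1}(D_x)}.
\end{equation}

Given $\e>0$, we choose finitely many typical local stable manifolds such that every unstable ball of radius $\e$ meets one of them. On these manifolds $|\sigma|$ is bounded by some $C_\e$. By the product structure of equilibrium states, almost every unstable leaf meets them only at typical points. So $\|\sigma\|_{C^0(D_x)}\le C_\e+2\e\|\sigma\|_{C^1(D_x)}$. We combine this with the interpolation inequality
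$$
\|\sigma\|_{C^{N-1}(D_x)}\le\e'\,b(x)+C'_{\e'}\|\sigma\|_{C^0(D_x)}.
$$
Choosing first $\e'$ and then $\e$ small, we bound the last term in \eqref{recursion} by $\frac12b(x)+C''$. Hence $b(x)\le\frac12b(f^{-n}x)+2C''$, and by recurrence $b\le4C''$ almost everywhere.

Thus all derivatives of $\sigma$ along almost all unstable leaves are uniformly bounded, and the same holds along stable leaves. By the product structure, $\sigma$ has a continuous version on $M$, which is then uniformly $C^\infty$ along all stable and unstable leaves. By Journ\'e's theorem \cite{J} it is $C^\infty$. The last statement follows since $G$ is reductive when (ii) fails. \qed

\end{document}
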